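\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cG{\mathcal G}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cV{\mathcal V}
\newcommand\bH{\mathbb H}
\newcommand\bL{\mathbb L}
\newcommand\bZ{\mathbb Z}
\newcommand\sH{\mathsf H}
\newcommand\fgl{\mathfrak{gl}}
\newcommand\fm{\mathfrak m}
\newcommand\one{\mathbf 1}
\newcommand\be{\mathbf e}
\newcommand\bn{\mathbf n}
\newcommand\red{\mathrm{red}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
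\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Fr}{Fr}

\title{Cohomological finite generation for reductive supergroups\\ and group schemes in tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cG$ be an affine supergroup scheme of finite type over an algebraically closed field $k$ of characteristic $p>0$ or, more generally, an affine group scheme of finite type in a Verlinde category $\Ver_{p^n}$. We prove that $H^*(\cG,A)$ is finitely generated for every finitely generated commutative $\cG$-algebra $A$ if and only if the algebraic group $\cG(k)$ is reductive. This extends the theorem of Touz\'e and van der Kallen to $GL(m|n)$ and all its relatives. The proof uses a universal property of the tilting modules of $GL_N$ to map the derived category of $GL_N$ to that of $\cG$, and studies this functor by passing to modules over an internal commutative algebra $I$. We conclude by showing that finite generation of invariants and of cohomology are equivalent in every finitely generated tensor category that maps to a finite one.
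\end{abstract}

\tableofcontents

\section{Introduction}

All tensor categories in this paper are symmetric and rigid, and the ground field $k$ is algebraically closed of characteristic $p>0$. Let $\cG$ be an affine group scheme of finite type in the category of supervector spaces, or in one of the Verlinde categories $\Ver_{p^n}$ of \cite{BEO}. We determine when $\cG$ has \emph{cohomological finite generation}, meaning that $H^*(\cG,A)$ is a finitely generated algebra whenever $\cG$ acts on a finitely generated commutative algebra $A$. This happens exactly when the algebraic group $\cG(k)$ is reductive (Theorem~\ref{th:main}). The basic example is the general linear supergroup $GL(m|n)$.

For ordinary group schemes the problem has a long history. In degree zero it is the finite generation of invariants, settled by Hilbert, Nagata and Haboush. Finite group schemes were treated by Friedlander and Suslin \cite{FS}. Van der Kallen conjectured the statement for all reductive groups, and the conjecture was proved in \cite{TvdK} with the help of Touz\'e's universal classes \cite{Tou}. Drupieski \cite{Dru} then extended the Friedlander--Suslin theorem to finite supergroup schemes, and the underlying functor cohomology was developed further in \cite{DK}. To our knowledge the analogue of \cite{TvdK} has remained open, even for $GL(m|n)$. In Verlinde categories, finite generation of invariants is studied in \cite{Ven,Cou1,Cou2,CFNO}, and the cohomology of $\Ver_{p^n}$ itself in \cite{BE}.

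A finite group scheme has finite $\cG(k)$, so our theorem includes the symmetric case of \cite[Conjecture 2.18]{EO}, a case singled out in \cite{CF}. For us this is an intermediate step, and the subject of the paper is groups of positive dimension. There the cohomology of a finite normal subgroup $\cN\subset\cG$ is not enough. One has to lift a whole $\cG/\cN$-equivariant \emph{algebra} of classes from $\cN$ to $\cG$. For $GL_N$ this is what Touz\'e's classes achieve.

We transport those classes by a strategy resembling that of Chirvasitu and Penkov \cite{CP}. They combine two devices. The first is a universal property, which maps a category of representations of a general linear Lie algebra to an arbitrary tensor category. The second is the passage to free modules over a commutative algebra $I$, the injective hull of the unit, over which the troublesome extensions split. Here the universal category is that of tilting modules for $GL_N$. An object of $\Rep\cG$ yields a monoidal functor $F:D^b(GL_N)\to D^b(\cG)$, although there is no corresponding homomorphism $\cG\to GL_N$. The algebra $I$ is a Frobenius twist of the injective module $\cO(GL_N)$. It splits all extensions between Frobenius twists, and its modules are the representations of a Frobenius kernel. Section~\ref{se:F} constructs $F$, and Section~\ref{se:I} studies it on $I$-modules.

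The outcome is a tuple of matrices which is semistable for a grading on $k^N$. Semistability has two consequences. It splits certain complexes over $\cN$, by a variant of Deligne's degeneration criterion \cite{Del68}. It also supplies enough invariants of a unipotent group, much as in the Kirwan--Ness theory of unstable points, and in Section~\ref{se:lift} we show that these invariants lift to $\cG$. The last step, through the Hochschild--Serre spectral sequence, follows van der Kallen \cite{vdK}.

Finally, Section~\ref{se:app} states the result for supergroups and for abstract tensor categories.

\section{Preliminaries}

\subsection{Notation}

A \emph{tensor category} is a $k$-linear abelian rigid symmetric monoidal category with objects of finite length and $\mathrm{End}(\one)=k$. Monoidal functors are $k$-linear and symmetric, and a \emph{tensor functor} is an exact monoidal functor. We write $\cC^{\bZ}$ for the tensor category of finitely supported graded objects of $\cC$, with the Koszul sign rule. Total cohomology $H^*:D^b(\cC)\to\cC^{\bZ}$ is monoidal.

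We denote by $A^dX$ the image of the antisymmetrizer on $X^{\otimes d}$. If $\cC$ has moderate growth, then $A^dX=0$ for $d\gg0$ by \cite[Proposition 4.7]{CEO}.

An algebraic group is called \emph{reductive} if its identity component is. In particular, finite groups are reductive.

For morphisms $\zeta_1,\dots,\zeta_s$ from $\one$ to invertible objects of a tensor triangulated category, $\Kos(\zeta_1,\dots,\zeta_s)$ is the tensor product of their cones. Each $\zeta_i^2$ acts on it by zero \cite[\S2]{Bal}.

\subsection{Group schemes in tensor categories}

Let $\cV$ be $\Ver_{p^n}$ or, for odd $p$, the category of supervector spaces. It is a finite tensor category, and we fix a projective generator $P$. For odd $p$ let $\Pi\in\cV$ be the odd line, and for $p=2$ put $\Pi=\one$. An object of $\Ind\cV$ is \emph{trivial} if it is a sum of copies of $\one$. We identify trivial objects with vector spaces.

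\begin{lemma}\label{le:V}
Every non-zero commutative algebra of finite length in $\cV$ has an algebra morphism to $\one$. Every tensor functor $\Rep GL_N\to\cV$ takes values in trivial objects.
\end{lemma}
\begin{proof}
A simple quotient $A$ of the algebra is exact by \cite{CST}. Its modules therefore form a finite tensor category, onto which $\cV$ surjects. Since $\cV$ is incompressible \cite{BEO}, we get $A=\one$.

For the second claim, the subquotients of the objects in the image form a category $\Rep K'$ for a group scheme $K'$ \cite[Proposition 1]{Bez}, and $K'$ is finite because $\cV$ is. The first claim applied to $\cO(K')$ gives a fixed point for the translation action of $K'$ on itself. Hence $K'=1$.
\end{proof}

Fix an affine group scheme $\cG$ of finite type in $\cV$, that is, a finitely generated commutative Hopf algebra $\cO(\cG)$ in $\Ind\cV$. Let $\cC=\Rep\cG$ be the tensor category of its comodules in $\cV$. It has moderate growth. A \emph{$\cG$-module} is an object $M$ of $\Ind\cC$, and $H^*(\cG,M):=\Ext^*(\one,M)$.

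A commutative $\cG$-algebra $A$ is \emph{finitely generated} if it is a quotient of a symmetric algebra $S(Y)$ with $Y\in\cC$. An $A$-module in $\Ind\cC$ is \emph{finite} if it is a quotient of some $A\otimes Y$. When $A$ is trivial as an object of $\Ind\cV$, a module $M$ is finite exactly when $\Hom_{\cV}(P,M)$ is finitely generated over $A$.

The quotient of $\cO(\cG)$ by the common kernel of all algebra morphisms to $\one$ defines a reduced algebraic group $\cG_{\red}\subset\cG$, with points $\cG(k)$. An \emph{ordinary quotient} $K$ of $\cG$ is given by a finitely generated Hopf subalgebra $\cO(K)\subset\cO(\cG)$ that is trivial in $\Ind\cV$. Then $\Rep K$ is a tensor subcategory of $\cC$.

We put $\bL:=\Pi[1]$. This invertible object has trivial self-symmetry, and $\bL^2\cong\one[2]$.

\subsection{Cohomology of algebraic groups}

We recall the results on ordinary groups that we need.

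\begin{theorem}[\cite{TvdK}]\label{th:tvdk}
An algebraic group $K$ is reductive if and only if $B^K$ is finitely generated for every finitely generated commutative $K$-algebra $B$. In that case $H^*(K,B)$ is finitely generated, and $H^*(K,M)$ is a finitely generated module over it for every finite $B$-module $M$ with a compatible $K$-action.
\end{theorem}

The first sentence is classical and is due to Nagata, Haboush and Popov.

Let $G=GL_N$, with natural module $V$, Lie algebra $\fgl$ and Frobenius endomorphism $\Fr$. We write $M^{(r)}$ for the pullback of $M$ along $\Fr^r$, and $G_r$ for the kernel of $\Fr^r$. The category $D^b(G)$ is formed from finite-dimensional modules. For $r\ge1$ put
\[
\sH:=H^{\mathrm{ev}}(G_r,k),\qquad W:=\fgl^{\oplus r}.
\]

\begin{theorem}[\cite{FS,Tou,TvdK,vdK}]\label{th:classes}
There are classes $c_j[n]\in H^{2np^{j-1}}(G,\Gamma^n(\fgl^{(r)}))$, for $1\le j\le r$ and $n\ge1$, with the following properties, where $e_j:=c_j[1]$.
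\begin{enumerate}[(a)]
\item The inclusion $\Gamma^n(\fgl^{(r)})\subset(\fgl^{(r)})^{\otimes n}$ sends $c_j[n]$ to $e_j^{\cup n}$.
\item The matrix entries of the restrictions of the $e_j$ to $G_r$ define a finite morphism $\beta:\Spec\sH\to W$. It intertwines conjugation by $g\in G(k)$ with the adjoint action of $\Fr^r(g)$.
\end{enumerate}
\end{theorem}

The class $c_j[n]$ is obtained from Touz\'e's class in $H^{2np^{j-1}}(G,\Gamma^{np^{j-1}}(\fgl^{(1)}))$ by projecting to $\Gamma^n(\fgl^{(j)})$ and twisting $r-j$ times. Part (b) is \cite[Theorem 1.5]{FS}.

For a finite-dimensional $G_r$-module $D$, let $|D|\subset\Spec\sH$ be the zero set of the annihilator of $\Ext^*_{G_r}(D,D)$.

\begin{theorem}\label{th:supp}
\begin{enumerate}[(a)]
\item \emph{(\cite[Theorem 5.2, Corollary 6.8]{SFB})} There is a finite bijective $G(k)$-equivariant morphism from the scheme of homomorphisms $\phi:\mathbb G_{a(r)}\to G$ to $\Spec\sH$. If $\phi^*D$ has a trivial direct summand, then the image of $\phi$ lies in $|D|$.
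\item \emph{(\cite[Theorem 6.3]{FP}, \cite{BIKP})} If $D\ne0$ and $|D|$ is the zero set of homogeneous elements $f_1,\dots,f_m\in\sH$, then $\Kos(f_1,\dots,f_m)$ lies in the thick tensor ideal of $D^b(G_r)$ generated by $D$.
\end{enumerate}
\end{theorem}

We also use the following standard facts \cite{Jan}. The category $\Tilt G$ of tilting modules is generated by the $\Lambda^jV$ and $\det^{-1}$ under sums, summands and tensor products, and $K^b(\Tilt G)\simeq D^b(G)$. A module with a good filtration has a finite left resolution by tilting modules. Every simple $G_r$-module extends to $G$.

\section{The functor $F$}\label{se:F}

\subsection{Universality}

\begin{proposition}\label{pr:univ}
Let $X\in\cC$ be non-zero, let $N$ be maximal with $A^NX\ne0$, and put $G=GL_N$. There is a monoidal functor $\Tilt G\to\cC$ sending $\Lambda^jV$ to $A^jX$. It induces an exact monoidal functor
\[
F:D^b(G)\to D^b(\cC),\qquad F(V)=X,
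\]
and $H^iF(M)=0$ for $i>0$ whenever $M$ has a good filtration.
\end{proposition}
\begin{proof}
For a $kS_d$-module $M$, let $F_X(M)$ be the image of the norm map
\[
(M\otimes X^{\otimes d})_{S_d}\to(M\otimes X^{\otimes d})^{S_d}.
\]
Norm maps are compatible with Shapiro isomorphisms and with external tensor products. Hence $F_X$ is a monoidal quotient of the usual Schur functor, with respect to the induction product. It sends the sign module $\mathrm{sgn}_d$ to $A^dX$.

Let $\mathcal W$ be the Karoubian monoidal category generated by the sign modules. By Donkin's skew Howe duality (\cite[\S3]{Don}, \cite[\S4]{BEEO}), $F_V$ identifies the polynomial tilting modules of $G$ with the quotient of $\mathcal W$ by the tensor ideal generated by the $\mathrm{sgn}_d$, $d>N$. So $F_X$ descends to polynomial tilting modules.

The symmetry of $\det\otimes\det$ is the identity, hence so is that of $Y\otimes Y$ for $Y=A^NX$. Thus the identity of $Y\otimes Y^*$ factors through $\one$, and $Y$ is invertible. The functor therefore extends to $\Tilt G$, and then termwise to $K^b(\Tilt G)$. The last claim follows by taking a left resolution by tilting modules.
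\end{proof}

\subsection{Frobenius twists}

The functor $F$ does not preserve the abelian categories. It does, however, behave well on high Frobenius twists.

\begin{theorem}\label{th:twist}
For $r\gg0$ there are a homomorphism $\cG\to G$ and a cocharacter $\mu$ of $G$ commuting with its image, such that
\[
H^iF(M^{(r)})\cong M_i\otimes\Pi^{\otimes i}
\]
naturally and monoidally in $M\in\Rep G$. Here $M_i$ is the $i$-th weight space of $\mu$, regarded as a $\cG$-module.
\end{theorem}

We first prove a statement designed for induction. Put $\cC_{(0)}=\cC$ and $\cC_{(s+1)}=\cC_{(s)}^{\bZ}$. An object $Y$ of $\cC_{(s)}$ has a finite set of degrees $\deg Y\subset\bZ^s$. A monoidal functor $E:\Tilt G\to\cC_{(s)}$ gives a monoidal functor $h_E:D^b(G)\to\cC_{(s+1)}$, obtained by applying $E$ to a tilting complex and taking cohomology. We call an object of $\cC_{(s+1)}$ \emph{pure} if the last coordinate of each of its degrees is zero.

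\begin{lemma}\label{le:degrees}
For every such $E$ there is an $r$ with $\deg h_E(M^{(r)})\subset p\bZ^{s+1}$ for all $M\in\Rep G$.
\end{lemma}
\begin{proof}
Let
\[
\Sigma(E):=\{(j,\gamma)\mid 0\le j\le N,\ \gamma\in\deg E(\Lambda^jV)\},
\]
and let $\rho(E)$ be the dimension of the real span of this set. If $E(T)$ has $m$ non-zero summands, the antisymmetrizer on $E(T)^{\otimes m}$ is non-zero, and so $m\le\dim T$. Hence $\rho(E)\le2^N$. We use descending induction on $\rho(E)$, for all $s$ at once. For $t\ge1$ define a monoidal functor $E_t:\Tilt G\to\cC_{(s+1)}$ by $E_t(T)=h_E(T^{(t)})$.

\medskip
\textbf{1: All $E_t(\Lambda^jV)$ are pure.} Let $\mathcal R$ be the class of modules $M$ such that $h_E(M^{(t)})$ lies in cohomological degrees $\le0$ for all $t\ge0$. It contains the tilting modules. It is closed under tensor products, summands, extensions and twists, and it contains every module with a finite left resolution by modules in $\mathcal R$.

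In particular $S^nV\in\mathcal R$. The truncated symmetric power $\overline S{}^nV$, obtained by killing $p$-th powers, has a Koszul resolution with terms $(\Lambda^iV)^{(1)}\otimes S^{n-pi}V$, so it lies in $\mathcal R$. The divided power $\Gamma^nV$ has a filtration with factors $\bigotimes_t(\overline S{}^{n_t}V)^{(t)}$, so it lies in $\mathcal R$ too. Tensor products of divided powers are projective generators for the Schur algebras, which have finite global dimension. Hence $\mathcal R$ contains all modules.

By duality, every $h_E(M)$ is pure. So $h_E$ restricts to a tensor functor $\Rep G\to\cC_{(s)}$. For simple $M$, the twist $M^{(1)}$ is the image of the map $\Gamma^pM\to S^pM$ from invariants to coinvariants, and tensor functors preserve this construction. For $Y\in\cC_{(s)}$, a component of $Y^{\otimes p}$ of degree outside $p\bZ^s$ is induced from the trivial subgroup of $C_p\subset S_p$. On such a component the map from invariants to coinvariants is zero. Thus $r=1$ works for simple modules, and hence for all modules.

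\medskip
\textbf{2: Some $E_t(\Lambda^jV)$ is not pure.} Put $n=p^t$. We claim that for each vertex $(i,\gamma)$ of the convex hull of $\Sigma(E)$, the point $(i,n\gamma,0)$ belongs to $\Sigma(E_t)$.

The simple module $(\Lambda^iV)^{(t)}=L(n^i)$ occurs once in $(\Lambda^iV)^{\otimes n}$. The other composition factors are $L(\nu)$ for partitions $\nu$ strictly dominated by $(n^i)$. Such a $\nu$ has columns $\nu'_1,\dots,\nu'_n$, possibly empty and not all of length $i$. Then $E(\bigotimes_a\Lambda^{\nu'_a}V)$ has no component of degree $n\gamma$, since a vertex is not an average of other points of $\Sigma(E)$. The module $\bigotimes_a\Lambda^{\nu'_a}V$ has highest weight $\nu$. By induction on the dominance order, $h_E(L(\nu))$ therefore vanishes in all degrees $(n\gamma,*)$. In those degrees $h_E(L(n^i))$ thus agrees with $E(\Lambda^iV)^{\otimes n}$, which is non-zero in degree $(n\gamma,0)$. This proves the claim.

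Since $\Sigma(E_t)$ also contains a point with non-zero last coordinate, $\rho(E_t)>\rho(E)$. By induction there is an $r'$ with $\deg h_{E_t}(M^{(r')})\subset p\bZ^{s+2}$ for all $M$. Let $T^\bullet$ be a tilting complex representing $M^{(r')}$. The stupid filtration of $T^{\bullet(t)}$ gives a spectral sequence in $\cC_{(s)}$ with second page $h_{E_t}(M^{(r')})$, converging to $h_E(M^{(r'+t)})$. So $r=r'+t$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:twist}]
By Lemma~\ref{le:degrees}, for $r\gg0$ every $F(M^{(r)})$ has cohomology only in degrees divisible by $p$. All connecting maps therefore vanish, and
\[
M\mapsto\bigoplus_iH^iF(M^{(r)})\otimes\Pi^{\otimes i}
\]
is a tensor functor $\Rep G\to\cC$. By Lemma~\ref{le:V}, its composite with $\cC\to\cV$ is a fiber functor to vector spaces. We identify that composite with the forgetful functor. The action of $\cG$ then gives the homomorphism, and the grading by $i$ gives $\mu$.
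\end{proof}

Replacing $r$ by $r+s$ composes the homomorphism with $\Fr^s$. Also, $F(\det^{(r)})$ is a tensor power of $F(\det)$ and so lies in degree zero. Hence
\begin{equation}\label{eq:degzero}
\sum_i i\dim V_i=0.
\end{equation}

\subsection{A finite normal subgroup}

For a supergroup, one can take $B$ below to consist of $p$-th powers and $\cN$ to be a Frobenius kernel. Closely related results for Verlinde categories appear in \cite{Cou1,CS}. We prove the versions we need.

\begin{lemma}\label{le:noether}
Every finitely generated commutative $\cG$-algebra $A$ is finite over a finitely generated subalgebra $B$ which is a module over an ordinary quotient of $\cG$.
\end{lemma}
\begin{proof}
We may assume $A=S(Y)$ with $Y\ne0$. Apply Proposition~\ref{pr:univ} and Theorem~\ref{th:twist} to $Y$, and put $h(M)=\bigoplus_iH^iF(M)\otimes\Pi^{\otimes i}$, graded by $i$.

The bar resolution of $S^nV$ by tensor products of exterior powers begins with $\bigoplus V^{\otimes a}\otimes\Lambda^2V\otimes V^{\otimes n-2-a}\to V^{\otimes n}$. Therefore the commutative algebra $h(SV)$ lies in degrees $\le0$, and its degree zero part is $S(Y)$.

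The algebra $SV$ is free of finite rank over its subalgebra $(SV)^{(r)}$. Filtering by the degree of the generators, we get a finite filtration with factors $(SV)^{(r)}\otimes M$, where the $M$ are finite-dimensional $G$-modules. By the long exact sequences, $h(SV)$ is finite over the noetherian ring $h((SV)^{(r)})=S(\bigoplus_iV_i)$. The $V_i$ with $i>0$ map to zero in $h(SV)$. Hence $S(Y)$ is finite over the image $B$ of $S(V_0)$. The group $\cG$ acts on $V_0$ through its image in $G$, which is an ordinary quotient.
\end{proof}

\begin{proposition}\label{pr:N}
There is a reduced ordinary quotient $K$ of $\cG$, with kernel $\cN$, such that the following hold.
\begin{enumerate}[(a)]
\item The homomorphism $\cG_{\red}\to K$ is finite and surjective.
\item For each ordinary quotient $K'$ we have $\cO(K')^{p^s}\subset\cO(K)$ for $s\gg0$.
\item The tensor category $\cC_0:=\Rep\cN$ is finite. Its ind-completion is equivalent to the category of $\cO(K)$-modules in $\Ind\cC$, and restriction corresponds to $\cO(K)\otimes\bullet$.
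\item Some non-zero $X\in\cC$ is projective in $\cC_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Lemma~\ref{le:noether} to the regular representation. A subcomodule of $\cO(\cG)$ lies in the span of its matrix coefficients, so $\cO(\cG)$ is finite over $\cO(K)$ for some ordinary quotient $K$.

For every such $K$, the fibers of $\cG\to K$ over $k$-points are non-zero algebras of finite length, by Nakayama's lemma. They have points by Lemma~\ref{le:V}, and this gives (a). Choose $K$ so that the finite kernel of $\cG(k)\to K(k)$ is minimal. Replacing $\cO(K)$ by $\cO(K)^{p^s}$, we can assume that $K$ is reduced.

(b) Let $K''$ be the ordinary quotient generated by $\cO(K)$ and $\cO(K')$. By minimality, $K''\to K$ is bijective on points. Its kernel is thus infinitesimal, and lies in a Frobenius kernel of $K''$.

(c) The algebra $\cO(\cN)$ has finite length, so $\cC_0$ is finite. The coherent sheaf $\Hom_{\cV}(P,\cO(\cG))$ on the reduced group $K$ is invariant under all translations, by (a). It is therefore locally free. The socle filtration in $\Ind\cV$ of any $\cO(K)$-module is finite, and its layers are sums of modules $L\otimes M$, with $L\in\cV$ simple and $M$ an ordinary module. It follows that $\cO(\cG)$ is faithfully flat over $\cO(K)$. Since $\cG\times_K\cG\cong\cG\times\cN$, the claim follows by faithfully flat descent.

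(d) Let $\Gamma$ be the kernel of $\cG_{\red}\to K$, and embed $\cG_{\red}$ in some $GL_n$. As $\cO(GL_n)$ is injective over $\Gamma$, the inclusion of the constants into some finite-dimensional $GL_n$-submodule $Q$ factors through an injective $\Gamma$-module. For a sufficiently high Steinberg module $St$, the module $St\otimes(Q/k)^*$ has a good filtration by Kempf's theorem. Then $St\to St\otimes Q$ splits, and so $St$ is injective over $\Gamma$.

Put $Y=St\otimes St^*\otimes P$, and let $X=(\cO(\cG)\otimes Y)^{\cG_{\red}}$ be the induced $\cG$-module. It is non-zero because $\Hom(\one,Y)\ne0$. The space $\Hom_{\cV}(P,X)$ consists of the invariant sections of an equivariant coherent sheaf on $K=\cG_{\red}/\Gamma$. It is thus finite-dimensional, and $X\in\cC$.

The $\cG$-module $\cO(K)\otimes X$ is induced from the injective $\cG_{\red}$-module $\cO(K)\otimes Y$, so it is injective. If $M$ is any $\cO(K)$-module, then $X\otimes M$ is a summand of $\cO(K)\otimes X\otimes M$, and so is injective as well. By (c), $H^{>0}(\cN,X\otimes Y')=0$ for all $Y'\in\cC_0$. Hence $X$ is injective in $\cC_0$, and therefore projective.
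\end{proof}

By (c), the functors $H^j(\cN,\bullet)=H^j(\cG,\cO(K)\otimes\bullet)$ are the derived functors of the right adjoint of $\Ind\Rep K\subset\Ind\cC$. So we have the multiplicative Hochschild--Serre spectral sequence
\begin{equation}\label{eq:HS}
E_2^{i,j}(M)=H^i(K,H^j(\cN,M))\Longrightarrow H^{i+j}(\cG,M).
\end{equation}

\section{The algebra $I$ and the cohomology of $\cN$}\label{se:I}

From now on $X$ is as in Proposition~\ref{pr:N}(d), and $G$ and $F$ are attached to $X$. We fix $r\ge1$ so large that Theorem~\ref{th:twist} holds and the homomorphism $\cG\to G$ factors through $K$. This is possible by Proposition~\ref{pr:N}(b). Put $q=p^r$. The \emph{degree} of a vector in a $G$-module is its $\mu$-weight.

Let $F_0:D^b(G)\to D^b(\cC_0)$ be $F$ followed by restriction, and let $P_0$ be a projective generator of $\cC_0$. For a complex $Y$ of $\cN$-modules, put
\[
\bH(Y):=\bigoplus_n\Hom(\one,Y\otimes\bL^n),\qquad R:=\bH(\one).
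\]
The graded ring $R$ is commutative, with $R^0=k$ and $R^{\mathrm{ev}}=H^{\mathrm{ev}}(\cN,\one)$. We write $R^+$ for its ideal of positive degree.

\subsection{Modules over the algebra $I$}\label{sub:I}

Let $G$ act on $\cO(G)$ by right translation, and put
\[
I:=\cO(G)^{(r)}=\mathrm{Ind}_{G_r}^Gk.
\]
This is a commutative algebra in the category of rational $G$-modules. Its modules are the $G_r$-modules, and free $I$-modules correspond to restrictions of $G$-modules. We now extend the functors defined by $F_0$ to $I$-modules.

Let $\tau:D^b(\cC_0)\to\cA$ be one of three monoidal functors: the identity, total cohomology, or the quotient by perfect complexes. For $Z\in\cA$, $C\in D^b(G)$ and $D\in D^b(G_r)$, define
\[
\eta_Z(C):=\bigoplus_n\Hom_{\cA}(Z,\tau F_0(C)\otimes\bL^n),\qquad
\widetilde\eta_Z(D):=\varinjlim_{C|_{G_r}\to D}\eta_Z(C).
\]
The colimit is over all $C\in D^b(G)$ equipped with a morphism to $D$ in $D^b(G_r)$. It is filtered, and $\widetilde\eta_Z$ is homological whenever $\eta_Z$ is \cite[\S2.1]{Kra}. The latter holds for every $Z$ in the first and third cases, and for projective $Z$ in the second.

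Tensor products give associative and symmetric pairings
\[
\widetilde\eta_{\one}(D)\otimes\widetilde\eta_Z(D')\to\widetilde\eta_Z(D\otimes D').
\]
Thus $\widetilde\eta_{\one}(k)$ is a commutative ring acting on every $\widetilde\eta_Z(D)$. Each $f\in\sH$ defines an element $\hat f\in\widetilde\eta_{\one}(k)$, and $\widetilde\eta_Z(f\otimes\mathrm{id}_D)$ is multiplication by $\hat f$. The map $f\mapsto\hat f$ is a ring homomorphism. Duality gives
\begin{equation}\label{eq:proj}
\widetilde\eta_Z(C\otimes D)\cong\widetilde\eta_{Z\otimes\tau F_0(C)^*}(D).
\end{equation}

By adjunction, $\widetilde\eta_Z(C)=\varinjlim\eta_Z(C\otimes I_\alpha)$ for $C\in D^b(G)$, where $I_\alpha$ runs over the finite-dimensional submodules of $I$. Suppose that there is an isomorphism of monoidal functors on $\Rep G$
\begin{equation}\label{eq:split}
\tau F_0(M^{(r)})\cong\bigoplus_iM_i\otimes\bL^{-i}.
\end{equation}
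Applying it to the $I_\alpha$, we obtain
\begin{equation}\label{eq:free}
\widetilde\eta_Z(C)\cong\eta_Z(C)\otimes\cO(G)\qquad\text{for }C\in D^b(G),
\end{equation}
compatibly with the pairings.

The class $e_j$ then gives an element $\be_j\in\fgl\otimes\eta_{\one}(k)$. A linear form $\ell$ on $\fgl$ is a $G_r$-morphism $\fgl^{(r)}\to k$, adjoint to the matrix coefficient map $\fgl^{(r)}\to I$. Consequently
\begin{equation}\label{eq:entry}
\hat f(g)=\ell(g\,\be_j\,g^{-1})\qquad\text{for }f=\ell(e_j)\in\sH\text{ and }g\in G(k).
\end{equation}

\subsection{Semistability}

In this subsection $\tau$ is total cohomology. Then \eqref{eq:split} holds by Theorem~\ref{th:twist}, and $\eta_{\one}(k)=k$. We write $\bar f\in\cO(G)$ for $\hat f$, and $b_j\in\fgl$ for $\be_j$. The matrix $b_j$ is homogeneous of degree $2p^{j-1}$. Put $b=(b_1,\dots,b_r)\in W$.

Let $\fm\subset\cO(G)$ be the ideal of the identity, and let $x_0\in\Spec\sH$ be the point $f\mapsto\bar f(1)$. By \eqref{eq:entry}, $\beta(x_0)=b$. Let $\phi_0:\mathbb G_{a(r)}\to G$ correspond to $x_0$ under Theorem~\ref{th:supp}(a).

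\begin{lemma}\label{le:nak}
If $D$ is a finite-dimensional $G_r$-module with $x_0\in|D|$, then $\widetilde\eta_{P_0}(D)\ne\fm\,\widetilde\eta_{P_0}(D)$.
\end{lemma}
\begin{proof}
Simple $G_r$-modules extend to $G$. So by \eqref{eq:free}, all values of $\widetilde\eta_{P_0}$ are finitely generated over $\cO(G)$. By \eqref{eq:proj}, the objects $D'$ with $\widetilde\eta_{P_0}(D')_{\fm}=0$ form a thick tensor ideal.

If the lemma fails, this ideal contains $D$ by Nakayama's lemma. It then contains $\Kos(f_1,\dots,f_m)$, where the $f_i$ are homogeneous and define $|D|$. But $\widetilde\eta_{P_0}(k)_{\fm}\ne0$, and each $\bar f_i$ lies in $\fm$. An element of $\fm$ has non-zero cokernel on any non-zero finitely generated $\cO(G)_{\fm}$-module. Taking the cones one at a time, we get $\widetilde\eta_{P_0}(\Kos(f_1,\dots,f_m))_{\fm}\ne0$, a contradiction.
\end{proof}

\begin{proposition}\label{pr:ss}
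Let $E\subset V$ be a subspace of dimension $d$ preserved by all the $b_j$. Then a generator $\xi$ of $\Lambda^dE\subset\Lambda^dV$ has no component of negative degree.
\end{proposition}
\begin{proof}
Let $E'$ and $\xi'\in\Lambda^dE'$ be obtained from $E$ and $\xi$ by taking $q$-th roots of coordinates. Let $\lambda$ be a cocharacter of weight $1$ on $E'$ and weight $0$ on a complement. Since $b$ preserves $E$, the curve $\Fr^r(\lambda(t))\cdot b$ has a limit at $t=0$. The morphisms of Theorems~\ref{th:classes}(b) and \ref{th:supp}(a) are finite, so $\lambda(t)\phi_0\lambda(t)^{-1}$ also has a limit. Hence $\phi_0$ preserves $E'$. As $\mathbb G_{a(r)}$ has no non-trivial characters, $\phi_0$ fixes $\xi'$.

Let $O=\bigoplus_nO_n$ be the homogeneous coordinate ring of the Grassmannian of $d$-planes in $V$. Thus $O_1=\Lambda^dV^*$, and each $O_n$ is a dual Weyl module. Let $\iota:O_1^{(r)}\to O_q$ be the $G$-morphism that raises the Pl\"ucker coordinates to the $q$-th power. Then $\iota(\ell)(\xi')=\ell(\xi)$ for $\ell\in O_1$. The quotient
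\[
D:=O/\bigl(\iota(\ell)-\ell(\xi)\mid\ell\in O_1\bigr)
\]
is a finite-dimensional $G_r$-algebra. Evaluation at $\xi'$ is a $\phi_0$-invariant retraction of its unit, so $x_0\in|D|$.

Suppose the claim fails. Then $\ell(\xi)=1$ for some homogeneous $\ell\in O_1$ of positive degree, and the unit of $D$ factors as
\[
k\xrightarrow{\ \ell\ }O_1^{(r)}\xrightarrow{\ \iota\ }O_q\longrightarrow D.
\]
Apply $\widetilde\eta_{\one}$ and use \eqref{eq:free}. The first map sends $1$ to an element of $O_1\otimes\cO(G)$ congruent to $\ell\otimes1$ modulo $\fm$. The second map is $\eta_{\one}(\iota)\otimes\mathrm{id}$. It kills $\ell\otimes1$, because $F_0(O_q)$ has no cohomology in positive degrees by Proposition~\ref{pr:univ}.

So the unit of the ring $\widetilde\eta_{\one}(D)$ lies in $\fm\,\widetilde\eta_{\one}(D)$. Since $\widetilde\eta_{P_0}(D)$ is a unital module over this ring, we contradict Lemma~\ref{le:nak}.
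\end{proof}

\begin{corollary}\label{co:centr}
No non-zero homogeneous $\theta\in\fgl$ of negative degree commutes with all the $b_j$.
\end{corollary}
\begin{proof}
For a graded subspace $E$, put $\delta(E)=\sum_ii\dim E_i$. Suppose that $\theta$ has degree $-a<0$ and commutes with the $b_j$. Its kernel and image are preserved by $b$, so $\delta$ is non-negative on both. On the other hand, \eqref{eq:degzero} gives $\delta(\ker\theta)+\delta(\operatorname{im}\theta)=-a\operatorname{rank}\theta$. Hence $\theta=0$.
\end{proof}

\subsection{Splitting}

\begin{proposition}\label{pr:split}
An isomorphism \eqref{eq:split} exists when $\tau$ is the identity, and it can be chosen to induce the isomorphism of Theorem~\ref{th:twist} on cohomology.
\end{proposition}
\begin{proof}
Put $\Omega(M)=\bH(F_0(M^{(r)}))$. Call $M$ \emph{split} if the map $\Omega(M)\to M$ given by cohomology is onto. Equivalently, $F_0(M^{(r)})$ is isomorphic to $\bigoplus_iM_i\otimes\bL^{-i}$.

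We first show that $V$ is split. For $Y\in\{\one,\Pi\}$, consider the spectral sequence
\[
E_2^{s,t}=V_t\otimes\Ext^s_{\cC_0}(Y,\Pi^{\otimes t})\Longrightarrow\Hom(Y,F_0(V^{(r)})[s+t]).
\]
Assume that the differentials before $d_a$ vanish for both choices of $Y$, where $a\ge2$. By linearity over Yoneda products, $d_a$ is determined by its values for $s=0$. These form an element
\[
\theta\in\fgl_{1-a}\otimes\Ext^a_{\cC_0}(\one,\Pi^{\otimes(a-1)}).
\]
The morphism $F_0(e_j):F_0(V^{(r)})\to F_0(V^{(r)})[2p^{j-1}]$ acts on the spectral sequence, and its action on $E_2$ is $b_j\otimes\mathrm{id}$. So $\theta$ commutes with the $b_j$, and $\theta=0$ by Corollary~\ref{co:centr}. The spectral sequence therefore degenerates, and $V$ is split.

The split modules are closed under sums, tensor products, duals and quotients, and hence under submodules. So every module is split.

It follows that $\Omega$ is a monoidal functor to graded free $R$-modules which reduces to the forgetful functor modulo $R^+$. It is exact by the graded Nakayama lemma. By \cite[Theorem 3.2]{DM}, the monoidal isomorphisms from $M\mapsto M\otimes R$ to $\Omega$ form a $G$-torsor over $R$. Since $G=GL_N$, this is the torsor of bases of $\Omega(V)$. Lifting a homogeneous basis of $V$ to homogeneous elements of $\Omega(V)$, we get a graded monoidal isomorphism $M\otimes R\cong\Omega(M)$ that is the identity modulo $R^+$. Finally, $\bH$ is fully faithful on finite sums of powers of $\bL$, which gives \eqref{eq:split}.
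\end{proof}

We fix such an isomorphism. From now on
\[
\hat f\in R\otimes\cO(G)\qquad\text{and}\qquad\be=(\be_1,\dots,\be_r)\in W\otimes R
\]
refer to the case where $\tau$ is the identity. Modulo $R^+$ they reduce to $\bar f$ and $b$.

\subsection{Finite generation over $\cN$}

Let $f_1,\dots,f_m$ be homogeneous generators of the annihilator of $\Ext^*_{G_r}(V,V)$ in $\sH$. Expand the $\hat f_i$ in a basis of $\cO(G)$, and let $\zeta_1,\dots,\zeta_s\in R$ be the non-zero homogeneous components of the coefficients.

\begin{proposition}\label{pr:fg}
The $\zeta_i$ have positive degree, and $x_0\in|V|$. If $B$ is a finitely generated commutative $K$-algebra and $M$ is a finite $B$-module in $\Ind\cC$, then $\bH(M)$ is finitely generated over $B[\zeta_1,\dots,\zeta_s]$. In particular, $R$ is finite over $k[\zeta_1,\dots,\zeta_s]$.
\end{proposition}
\begin{proof}
First let $\tau$ be total cohomology. Since $f_i\otimes\mathrm{id}_V=0$, the function $\bar f_i$ annihilates
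\[
\widetilde\eta_{P_0}(V)=\Hom(P_0,X)\otimes\cO(G)\ne0.
\]
So $\bar f_i=0$, which proves the first two claims.

Now let $\tau$ be the quotient by perfect complexes, and put $Z=\Kos(\zeta_1,\dots,\zeta_s)$. As $F_0(V)=X$ is projective, \eqref{eq:proj} shows that $\widetilde\eta_Z$ vanishes on the thick tensor ideal generated by $V$. By Theorem~\ref{th:supp}(b), it vanishes on $\Kos(f_1,\dots,f_m)$.

Each $\zeta_i^2$ kills $Z$, so each $\hat f_i$ acts nilpotently on all values of $\widetilde\eta_Z$. If $\widetilde\eta_Z(D\otimes\Kos(f_i))=0$, then $\hat f_i$ is also bijective on $\widetilde\eta_Z(D)$, and so $\widetilde\eta_Z(D)=0$. Removing the cones one at a time, we get $\widetilde\eta_Z(k)=0$, and $\eta_Z(k)=0$ by \eqref{eq:free}. The same applies to any object $Z\otimes Y$ in place of $Z$. Taking $Y=Z^*$ shows that $\mathrm{id}_Z$ vanishes in $\cA$. Thus $Z$ is perfect.

The $B$-module $\Hom_{\cN}(P_0,M)$ is finitely generated, and hence so is $\bH(Z\otimes M)$. Put $M_i=\Kos(\zeta_1,\dots,\zeta_i)\otimes M$. The graded module $\bH(M_{i-1})$ is bounded below, and its quotient by $\zeta_i$ embeds in $\bH(M_i)$. By the graded Nakayama lemma and descending induction on $i$, every $\bH(M_i)$ is finitely generated over the noetherian ring $B[\zeta_1,\dots,\zeta_s]$.
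\end{proof}

\section{The cohomology of $\cG$}\label{se:lift}

The splitting of Proposition~\ref{pr:split} need not be compatible with $K$, so we cannot expect the entries of $\be$ to lift to $\cG$. We use only those polynomials in the entries that do not depend on the splitting.

\subsection{Unipotent invariants}

Let $U\subset G$ be the unipotent subgroup that preserves the spaces $V_{\le i}=\bigoplus_{a\le i}V_a$ and acts trivially on their successive quotients. It is normalized by the image of $K$.

\begin{lemma}\label{le:sep}
If $w\in W$ satisfies $f(w)=f(b)$ for all $f\in\cO(W)^U$, then $w\in G\cdot b$.
\end{lemma}
\begin{proof}
For a subspace $E\subset V$, write $[E]$ for a generator of its top exterior power. Consider the following $U$-invariant vectors:
\begin{itemize}
\item[$-$] the finitely many distinct $[V_{\le i}]$;
\item[$-$] the vectors $[V_{\le i-1}]\wedge v$, for $v$ in a basis of $V_i$;
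\item[$-$] a generator of $\det^{-1}$.
\end{itemize}
Together they form a $U$-invariant vector $y$ in a $G$-module $Y$. We claim that no non-trivial cocharacter $\lambda$ makes $\lambda(t)(b,y)$ converge as $t\to0$.

Suppose that the limit exists, and let $E_{\ge c}\subset V$ be the sum of the $\lambda$-weight spaces of weight at least $c$. These subspaces are preserved by $b$. Choose a basis $(v_a)$ of $V$ adapted to both filtrations. Let $c_a$ be maximal with $v_a\in E_{\ge c_a}$, and let $i_a$ be minimal with $v_a\in V_{\le i_a}$. A wedge product of basis vectors has lowest $\lambda$-weight the sum of the corresponding $c_a$, and highest degree the sum of the corresponding $i_a$. Proposition~\ref{pr:ss} and the convergence of $\lambda(t)[V_{\le i}]$ give, respectively,
\[
\sum_{c_a\ge c}i_a\ge0\quad\text{for all }c,\qquad\qquad\sum_{i_a\le i}c_a\ge0\quad\text{for all }i.
\]
Moreover $\sum i_a=0$ by \eqref{eq:degzero}, and $\sum c_a=0$ because $y$ has components in both $\det$ and $\det^{-1}$. Summation by parts gives
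\[
0\le\sum_c\sum_{c_a\ge c}i_a=\sum_ac_ai_a=-\sum_i\sum_{i_a\le i}c_a\le0.
\]
So $\sum_{i_a\le i}c_a=0$ for every $i$. Convergence of $\lambda(t)([V_{\le i_a-1}]\wedge v_a)$ now gives $c_a\ge0$ for every $a$. Hence all $c_a$ vanish, which proves the claim.

By the Hilbert--Mumford criterion \cite{MFK}, the orbit of $(b,y)$ is closed and has finite stabilizers. It is therefore an entire fiber of the quotient map of $W\times Y$ by $G$. For a $G$-invariant function $\psi$ on $W\times Y$, the function $\psi(\bullet,y)$ is $U$-invariant. So $(w,y)$ lies in the same fiber.
\end{proof}

For $\bn=(n_1,\dots,n_r)$, put
\[
\cO(W)_{\bn}=\bigotimes_jS^{n_j}(\fgl^*),\qquad m(\bn)=\sum_j2p^{j-1}n_j.
\]
Let $\cO(W)^U_{\bn,d}$ be the space of $U$-invariants of degree $d$ in $\cO(W)_{\bn}$. These spaces are finite-dimensional $K$-modules, and we call them the \emph{components} of $\cO(W)^U$. The homomorphism
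\[
\varepsilon:\cO(W)\to R,\qquad f\mapsto f(\be),
\]
sends $\cO(W)^U_{\bn,d}$ into $R^{m(\bn)+d}$. Modulo $R^+$ it is evaluation at $b$.

\begin{proposition}\label{pr:finite}
There is a subalgebra $S\subset\cO(W)^U$, generated by finitely many components with $d$ even, such that $R$ is finite over $\varepsilon(S)$.
\end{proposition}
\begin{proof}
Let $J\subset R$ be the ideal generated by the images of the components with $m(\bn)+d>0$. Since $R$ is finitely generated, it suffices to show that $R^+$ is the only $k$-point of $R/J$. Indeed, finitely many elements of components then generate an ideal with radical $R^+$, and we can replace them by their squares.

Let $x$ be a $k$-point of $R/J$, and let $tx$, for $t\in k$, be its rescalings by the grading. For $f\in\cO(W)^U$ we have $f(\be(tx))=f(b)$. So $\be(tx)\in G\cdot b$ by Lemma~\ref{le:sep}.

Consider the morphism $\mathbb A^1\times G\to\Spec\sH$ sending $(t,g)$ to the point $f\mapsto\hat f(tx,g)$. By \eqref{eq:entry}, its image lies in $\beta^{-1}(G\cdot b)$. As $\beta$ is finite, this set is a finite union of orbits of the same dimension, and each of them is closed in it. The image is connected and contains $x_0$. It therefore lies in the orbit of $x_0$, which is contained in $|V|$.

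Thus $\hat f_i(tx,g)=0$ for all $i$, $t$ and $g$. This says that every $\zeta_i$ vanishes at $x$, and so $x=R^+$ by Proposition~\ref{pr:fg}.
\end{proof}

\subsection{Lifting}

\begin{proposition}\label{pr:lift}
Let $Y$ be a $K$-submodule of $\cO(W)^U_{\bn,d}$, with $d$ even. There is a morphism
\[
u_Y:Y\to\one[m(\bn)+d]
\]
in $D^b(\cC)$ whose restriction to $\cN$ is the linear map $\varepsilon:Y\to H^{m(\bn)+d}(\cN,\one)$. In particular, this linear map is $K$-equivariant.
\end{proposition}
\begin{proof}
The product of the classes $c_j[n_j]$ is a morphism $c:\cO(W)_{\bn}^{(r)}\to k[m(\bn)]$ in $D^b(G)$.

Let $M\subset\cO(W)_{\bn}$ be the $G$-submodule generated by $\cO(W)^U_{\bn,d}$. The latter space is stable under $U$ and under the centralizer of $\mu$. By density of the big cell, $M$ is spanned by its translates under the opposite unipotent group, which raises degrees. So $M_i=0$ for $i<d$, and $Y\subset M_d$.

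By Theorem~\ref{th:twist}, the complex $F(M^{(r)})\in D^b(\cC)$ has no cohomology below degree $d$, and its cohomology in degree $d$ is $M_d$. Truncation gives the first arrow in
\[
Y[-d]\longrightarrow F(M^{(r)})\longrightarrow F(\cO(W)_{\bn}^{(r)})\xrightarrow{\ F(c)\ }\one[m(\bn)].
\]
Let $u_Y$ be the shift of this composite by $d$.

Now restrict to $\cN$ and use \eqref{eq:split}. The first arrow is determined by its effect on cohomology, so it is the inclusion of $Y\subset M_d$ into the lowest summand. By naturality, the second arrow is given by the inclusion $M\subset\cO(W)_{\bn}$. By Theorem~\ref{th:classes}(a), the composite of $c$ with the surjection from $\bigotimes_j(\fgl^{*(r)})^{\otimes n_j}$ is the product of the $e_j^{\cup n_j}$. Since \eqref{eq:split} is natural and monoidal, the third arrow is therefore $\varepsilon$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
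Let $\cG$ be an affine group scheme of finite type in $\Ver_{p^n}$ or, for odd $p$, in supervector spaces. The following are equivalent.
\begin{enumerate}[(a)]
\item The algebraic group $\cG_{\red}$ is reductive.
\item The algebra $H^0(\cG,A)$ is finitely generated for every finitely generated commutative $\cG$-algebra $A$.
\item For every such $A$ and every finite $A$-module $M$, the algebra $H^*(\cG,A)$ is finitely generated and $H^*(\cG,M)$ is a finitely generated module over it.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (c) implies (b). By Proposition~\ref{pr:N}(a), condition (a) holds exactly when $K$ is reductive. Applying (b) to $K$-algebras and using Theorem~\ref{th:tvdk}, we see that (b) implies (a).

Assume (a). By Lemma~\ref{le:noether}, $A$ is finite over a finitely generated subalgebra $B$ on which an ordinary quotient acts. Replacing $B$ by $B^{p^s}$ and using Proposition~\ref{pr:N}(b), we can assume that $B$ is a $K$-algebra. Then $M$ is finite over $B$.

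Let $S$ be as in Proposition~\ref{pr:finite}. It is a finitely generated $K$-algebra, and $\varepsilon:S\to H^{\mathrm{ev}}(\cN,\one)$ is $K$-equivariant by Proposition~\ref{pr:lift}. The module $H^*(\cN,M)$ is a direct summand of $\bH(M\oplus(M\otimes\Pi))$. So it is finitely generated over $B\otimes S$, by Propositions~\ref{pr:fg} and \ref{pr:finite}. By Theorem~\ref{th:tvdk}, the algebra
\[
\Lambda:=H^*(K,B\otimes S)
\]
is finitely generated, and the page $E_2(M)$ of \eqref{eq:HS} is a noetherian $\Lambda$-module. The action is through the homomorphism
\[
\Lambda\to E_2(B)=H^*(K,B\otimes H^*(\cN,\one)).
\]

The image of this homomorphism consists of permanent cycles. To see this, let $Y=S\cap\cO(W)^U_{\bn,d}$ and $j=m(\bn)+d$. By adjunction, $\mathrm{id}_B\otimes u_Y$ gives a morphism
\[
(B\otimes Y)[-j]\to R\Hom_{\cN}(\one,B)
\]
in the derived category of $K$-modules, and it induces $\mathrm{id}_B\otimes\varepsilon$ on cohomology. The hypercohomology spectral sequence of the source is concentrated in one row, and that of the target is \eqref{eq:HS}. So $H^*(K,B\otimes Y)$ maps to permanent cycles. The algebra $S$ is the direct sum of the spaces $Y$, and the claim follows.

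Consequently $E_\infty(M)$ is a subquotient of $E_2(M)$ as a $\Lambda$-module, and so it is finitely generated. Choose finitely many homogeneous generators of $\Lambda$, and represent their images by classes in $H^*(\cG,B)$. The filtration on each $H^n(\cG,M)$ is finite. Hence $H^*(\cG,M)$ is finitely generated over the subalgebra generated by these classes. Applying this to $M$ and to $A$ proves (c).
\end{proof}

\section{Supergroups and abstract tensor categories}\label{se:app}

The cohomology of a supergroup is usually taken to be a superspace, whose odd part is $H^*(\cG,M\otimes\Pi)$ in our notation. Applying Theorem~\ref{th:main} to $M\oplus(M\otimes\Pi)$ gives the following.

\begin{corollary}
Let $p$ be odd, and let $\cG$ be an affine supergroup scheme of finite type with $\cG_{\red}$ reductive, for instance $GL(m|n)$, $OSp(m|2n)$, $Q(n)$ or $P(n)$. If $\cG$ acts on a finitely generated commutative superalgebra $A$, then the cohomology superalgebra of $\cG$ with coefficients in $A$ is finitely generated. The cohomology of any finite $A$-module with a compatible action is a noetherian module over it.
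\end{corollary}

\begin{remark}
Positive characteristic is essential. In characteristic zero, the odd additive supergroup acts on $k[x,dx]$ through the de Rham differential, and its algebra of invariants $k\oplus k[x]\,dx$ is not finitely generated.
\end{remark}

We end with a formulation that does not mention a group.

\begin{corollary}\label{co:cat}
Let $\mathcal D$ be a finitely generated tensor category which admits a tensor functor to a finite tensor category. Suppose that $\Hom(\one,A)$ is finitely generated for every finitely generated commutative algebra $A$ in $\Ind\mathcal D$. Then $\Ext^*(\one,A)$ is finitely generated for every such $A$, and $\Ext^*(\one,M)$ is a finitely generated module over it for every finite $A$-module $M$.
\end{corollary}
\begin{proof}
Every finite tensor category has a tensor functor to some $\cV=\Ver_{p^n}$, by \cite[Theorem B]{CF} (see also \cite{OAI}). By \cite[\S8]{Del90}, there is then an affine group scheme $\cG$ of finite type in $\cV$ with $\Rep\cG\simeq\mathcal D\boxtimes\cV$. It receives a homomorphism from the fundamental group $\pi$ of $\cV$, and $\mathcal D$ consists of the $\cG$-modules on which the two actions of $\pi$ agree.

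Let $K$ be as in Proposition~\ref{pr:N}. Conjugation by $\pi$ on $\cO(\cG)$ is the canonical action, which is trivial on $\cO(K)$. So the image $Z$ of $\pi$ in $K$ is finite and central, and $\Rep(K/Z)\subset\mathcal D$. By the hypothesis and Theorem~\ref{th:tvdk}, $K/Z$ is reductive. Hence so are $K$ and $\cG_{\red}$.

Now apply Theorem~\ref{th:main} to $A\boxtimes\one$ and $M\boxtimes\one$. By the K\"unneth formula,
\[
H^*(\cG,M\boxtimes\one)=\Ext^*_{\mathcal D}(\one,M)\otimes\Ext^*_{\cV}(\one,\one),
\]
and similarly for $A$. The result follows by killing the positive degree part of the second factor.
\end{proof}

By \cite[Conjecture 1.4]{BEO}, every finitely generated tensor category of moderate growth should admit a functor as in Corollary~\ref{co:cat}. That conjecture is not used above.

\end{document}
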